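\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{obs}[lemma]{Observation}

\renewcommand{\Pr}{\mathop{\bf Pr\/}}
\newcommand{\E}{\mathop{\bf E\/}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ES}{\mathrm{ES}}

\title{Monotone Paths, Integer Partitions and\\ the Happy Ending Theorem without Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Color the triples of $\{1,\ldots,N\}$ red and blue. An $n$-gon is a set of $n$ vertices formed by a red monotone path and a blue monotone path that have the same two endpoints and are otherwise disjoint. Let $H(n)$ be the least $N$ for which every coloring contains an $n$-gon. Peters and Szekeres proposed $H(n)=2^{n-2}+1$ as a combinatorial strengthening of the Erd\H{o}s--Szekeres conjecture on convex polygons. Balko and Valtr disproved the exact formula, and the growth rate of $H(n)$ has remained undetermined between $2^n$ and $4^n$.

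We prove that $H(n)\le 2^{n+O(n^{1/3})}$. Thus Suk's theorem, that $2^{n+o(n)}$ points in general position contain a convex $n$-gon, is a special case of a statement about arbitrary colorings. The proof is short and self-contained, and it has the following consequences.
\begin{itemize}
\item The error term $O(\sqrt{n\log n})$ of Holmsen, Mojarrad, Pach and Tardos for pseudo-configurations and for noncrossing convex bodies improves to $O(n^{1/3})$.
\item The conjecture of Erd\H{o}s, Tuza and Valtr, in which cups, caps and polygons are forbidden simultaneously, holds up to a factor $2^{o(n)}$, even for arbitrary colorings.
\end{itemize}
\end{abstract}

\section{Introduction}

\subsection{Background}

Let $\ES(n)$ be the least $N$ such that any $N$ points in general position in the plane include $n$ in convex position. Erd\H{o}s and Szekeres~\cite{ES35,ES60} proved that
\begin{equation}\label{eq:classical}
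2^{n-2}+1\le \ES(n)\le \binom{2n-4}{n-2}+1\;,
\end{equation}
and conjectured that the lower bound is the truth. Their upper bound comes from the cups-vs-caps theorem, which produces a single convex or concave chain of $n$ points. A general convex polygon consists of two such chains, a cup and a cap with common endpoints. The difference between $4^n$ and $2^n$ is the price of using only one of them.

It took eighty years to recover this loss. Suk~\cite{Suk} proved that $\ES(n)\le 2^{n+O(n^{2/3}\log n)}$. Holmsen, Mojarrad, Pach and Tardos~\cite{HMPT} reduced the error term to $O(\sqrt{n\log n})$ and extended the theorem to pseudo-configurations. A further improvement of the error term for point sets appears in a recent preprint of Hu, Shao and Shen~\cite{HSS}. The proofs in~\cite{Suk,HMPT} depend on planarity. They start from large clusters of points placed around a convex polygon, and use the positions of these clusters to join chains lying in different ones.

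\subsection{Polygons in colored hypergraphs}

The cups-vs-caps theorem itself is known to need no geometry. Chv\'atal and Koml\'os~\cite{CK} extended it to edge-weighted tournaments, and Fox, Pach, Sudakov and Suk~\cite{FPSS} placed it in the setting of ordered hypergraphs. Moshkovitz and Shapira~\cite{MS} then explained the binomial coefficient in~\eqref{eq:classical} by an injection from vertices to integer partitions. Our subject is whether the true exponential rate of $\ES(n)$ has an explanation of the same generality.

Consider a red/blue coloring of $K^3_N$, the set of all triples from $[N]=\{1,\ldots,N\}$. A \emph{red path} is a sequence $v_0<v_1<\cdots<v_\ell$ in which every three consecutive vertices form a red triple. The pairs $v_{i-1}v_i$ are its \emph{steps}, and $\ell$ is its \emph{length}.\footnote{In~\cite{MS} length counts triples. Counting pairs is more convenient here, since the number of vertices of a polygon is then the sum of the lengths of its two paths.} Blue paths are defined in the same way, so a single vertex or a single step is a path of both colors. For $n\ge3$, an \emph{$n$-gon} is a red path and a blue path of total length $n$ that have the same first vertex, the same last vertex, and no other common vertex. Let $H(n)$ be the least $N$ such that every coloring of $K^3_N$ contains an $n$-gon.

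If we order a planar point set from left to right and color triples by orientation, the $n$-gons are exactly the convex $n$-gons. Hence $\ES(n)\le H(n)$. Peters and Szekeres~\cite{SP}, in the paper that determined $\ES(6)$, conjectured that $H(n)=2^{n-2}+1$. Balko and Valtr~\cite{BV} refuted this by a computer search, already for $n=7$. Baek and Balko~\cite{BB} showed that $2^{n-2}+1$ is the correct threshold when the two paths are only required to share \emph{one} endpoint. A red path of length $n-1$ is closed into an $n$-gon by a single step, so the upper bound in~\eqref{eq:classical} holds for $H(n)$ too. As far as we know, no bound of the form $H(n)\le(4-\varepsilon)^n$ was available.

\subsection{Statement of results}

Our main theorem says that the prediction of Peters and Szekeres has the right exponential rate.

\begin{theo}\label{theo:main}
We have
$$2^{n-2}+1\le H(n)\le 2^{n+O(n^{1/3})}\;.$$
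\end{theo}

The lower bound is the one in~\eqref{eq:classical}. The upper bound contains Suk's theorem, and it also applies to the two extensions studied in~\cite{HMPT}. Given a pseudo-configuration (an acyclic uniform oriented matroid of rank $3$), remove a vertex of the convex hull, order the other points around it, and color triples by orientation. This is the standard encoding by a signotope (see~\cite{FW}), under which an $n$-gon is a set in convex position. Next, Dobbins, Holmsen and Hubard~\cite{DHH} proved that every family of pairwise noncrossing convex bodies in general position is in bijection with a pseudo-configuration, in such a way that subsets in convex position correspond to subfamilies in convex position. We obtain the following.

\begin{coro}\label{coro:geo}
There is a constant $c$ such that every pseudo-configuration, and every family of pairwise noncrossing convex bodies in general position in the plane, with at least $2^{n+cn^{1/3}}$ members has $n$ members in convex position.
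\end{coro}

For a set $X$ of vertices, let $R(X)$ and $B(X)$ be the lengths of the longest red path and the longest blue path inside $X$. The cups-vs-caps theorem states that
\begin{equation}\label{eq:cupcap}
|X|\le\binom{R(X)+B(X)}{R(X)}\le 2^{R(X)+B(X)}\;.
\end{equation}
Forbidding an $n$-gon gives $R(X),B(X)\le n-2$. The mechanism behind Theorem~\ref{theo:main} is that on a large subset, nearly the same bound holds for their \emph{sum}.

\begin{theo}\label{theo:structure}
Let $t\ge1$. Every coloring of $K^3_N$ with no $n$-gon has a set $Z$ of vertices with
$$|Z|\ge N\cdot n^{-O(n/t+\log n)}\qquad\text{and}\qquad R(Z)+B(Z)\le n+t\;.$$
\end{theo}

Let $a,b\le n-2\le a+b$. Erd\H{o}s, Tuza and Valtr~\cite{ETV} constructed a set of $\sum_{i=n-2-b}^{a}\binom{n-2}{i}$ points with no convex $n$-gon, no cup of $a+2$ points and no cap of $b+2$ points. They conjectured that this is optimal, and Baek~\cite{Baek} proved the case $b=2$. Theorem~\ref{theo:structure} confirms the conjectured exponential rate for all $a$ and $b$ linear in $n$.

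\begin{coro}\label{coro:ETV}
Let $a,b\le n-2\le a+b$. If a coloring of $K^3_N$ has no $n$-gon, no red path longer than $a$ and no blue path longer than $b$, then
$$N\le 2^{O(\sqrt n\log n)}\sum_{i=n-2-b}^{a}\binom{n-2}{i}\;.$$
\end{coro}

The proofs start from the partitions of Moshkovitz and Shapira. They used the fact that different vertices receive different partitions. We use the fact that, among vertices whose partitions are \emph{close}, the colors of many triples are forced. This allows paths to be cut and glued, and it takes the place of the geometry in Suk's argument. Dependent random choice (see~\cite{FS}) is then used to close the glued paths into a polygon.

\paragraph*{Organization:}
In Section~\ref{sec:closing} we recall the partitions of~\cite{MS}, prove our main lemma on closing paths into polygons, and deduce Theorem~\ref{theo:structure} and Corollary~\ref{coro:ETV}. This already gives $H(n)=2^{n+o(n)}$. In Section~\ref{sec:error} we show that a dense family of partitions has many members that are close to each other, and prove Theorem~\ref{theo:main}. Section~\ref{sec:conclude} lists open problems. Logarithms are in base $2$, implicit constants are absolute, and $x^+=\max(x,0)$.

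\section{From Monotone Paths to Polygons}\label{sec:closing}

\subsection{Partitions and thin sets}

Fix a coloring and a set $X$ of vertices, and put $R=R(X)$, $B=B(X)$. For $u<v$ in $X$, let $r(uv)$ be the length of the longest red path in $X$ whose last step is $uv$. Define $b(uv)$ likewise for blue, and call
$$C(uv)=(r(uv),b(uv))\in[R]\times[B]$$
the \emph{label} of $uv$. For $u<v<w$ in $X$,
\begin{equation}\label{eq:increase}
uvw\text{ red}\ \Rightarrow\ r(vw)>r(uv)\;,\qquad uvw\text{ blue}\ \Rightarrow\ b(vw)>b(uv)\;.
\end{equation}
Write $\preceq$ for the coordinatewise order. Following~\cite{MS}, let
$$D(v)=\{x\in[R]\times[B]: x\preceq C(uv)\text{ for some }u\in X,\ u<v\}\;.$$
By~\eqref{eq:increase} we never have $C(uv)\preceq C(tu)$ for $t<u<v$. Therefore
\begin{equation}\label{eq:MS}
C(uv)\in D(v)\setminus D(u)\qquad\text{for all }u<v\text{ in }X\;,
\end{equation}
and the down-sets $D(v)$ are distinct. Each is determined by the partition $B\ge\lambda_1(v)\ge\cdots\ge\lambda_R(v)\ge0$, and also by the conjugate partition $R\ge\lambda'_1(v)\ge\cdots\ge\lambda'_B(v)\ge0$, where
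$$\lambda_i(v)=|\{j:(i,j)\in D(v)\}|\;,\qquad \lambda'_j(v)=|\{i:(i,j)\in D(v)\}|\;.$$
Counting these partitions gives~\eqref{eq:cupcap}.

We will work with subsets of $X$ whose labels almost form an antichain. Labels are always computed in $X$, not in the subset.

\begin{definition}
Let $s\ge1$ be an integer. A nonempty set $Y\subseteq X$ is \emph{$s$-thin} if, whenever two pairs $e,e'$ inside $Y$ satisfy $C(e)\preceq C(e')$, we have $r(e')<r(e)+s$ and $b(e')<b(e)+s$.
\end{definition}

\begin{obs}\label{obs:glue}
Let $u<v<w$ lie in an $s$-thin set. If $r(vw)\ge r(uv)+s$ then $uvw$ is red. If $b(vw)\ge b(uv)+s$ then $uvw$ is blue.
\end{obs}
\begin{proof}
Suppose $r(vw)\ge r(uv)+s$. If $uvw$ were blue, then~\eqref{eq:increase} would give $C(uv)\preceq C(vw)$, contradicting thinness. The second statement is symmetric.
\end{proof}

\begin{obs}\label{obs:thin}
A nonempty set $Y\subseteq X$ is $s$-thin if either of the following conditions holds.
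\begin{enumerate}
\item[(i)] For all $u,v\in Y$ and all $i,j$, we have $|\lambda_i(u)-\lambda_i(v)|\le s$ and $|\lambda'_j(u)-\lambda'_j(v)|\le s$.
\item[(ii)] The functions $\lambda_i$ and $\lambda'_j$ are constant on $Y$ for all $i,j$ divisible by $s$.
\end{enumerate}
\end{obs}
\begin{proof}
Let $uv$ and $u'v'$ be pairs inside $Y$ with labels $(r,b)\preceq(r',b')$. By~\eqref{eq:MS}, every $i$ with $r\le i\le r'$ satisfies
$$\lambda_i(u)<b\le b'\le\lambda_i(v')\;.$$
Under (i) this gives $b'<b+s$. Under (ii) it shows that no multiple of $s$ lies in $[r,r']$, so $r'<r+s$. In both cases the conjugate partitions give the other inequality.
\end{proof}

\subsection{The closing lemma}

\begin{lemma}\label{lemma:closing}
Let $n$ be sufficiently large, and suppose the coloring has no $n$-gon. Suppose that $R+B\ge n+11s$ and that $Y\subseteq X$ is $s$-thin. Then there is a set $Z\subseteq Y$ with
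$$|Z|\ge |Y|/n^7\qquad\text{and}\qquad R(Z)+B(Z)\le R+B-s\;.$$
\end{lemma}

\begin{proof}
Assume there is no such set. We will construct an $n$-gon. Put $y=|Y|$ and $\eta=y/n^7$. A single vertex cannot serve as $Z$, so $y>n^7$. Call a red path \emph{long} if its length is at least $R-s$, and a blue path \emph{long} if its length is at least $B-s$. By our assumption,
\begin{equation}\label{eq:rich}
\text{every subset of $Y$ of size at least $\eta$ contains a long red path and a long blue path.}
\end{equation}
A \emph{left fork} is a long red path and a long blue path that have the same first vertex and are otherwise disjoint. A \emph{right fork} is defined in the same way, with a common last vertex.

\begin{claim}\label{claim:fork}
Every $W\subseteq Y$ with $|W|\ge4\eta$ contains a left fork and a right fork.
\end{claim}
\begin{proof}
Split $W$ into $W_1$ and $W_2$ by independent fair coins. For $v\in W$, let $E_v$ be the event that no long red path starts at $v$ and has all its other vertices in $W_1$. The set of $v\in W_1$ for which $E_v$ occurs contains no long red path, so it always has fewer than $\eta$ elements. Since $E_v$ is independent of the coin of $v$, we get $\sum_v\Pr(E_v)<2\eta$. The same bound holds for the analogous events $E'_v$, defined with blue paths and $W_2$. Hence some $v$ has $\Pr(E_v)+\Pr(E'_v)<1$, and an outcome avoiding both events gives a left fork. Right forks are found in the same way.
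\end{proof}

\paragraph{Cutting long paths.}
Let $e_1,\ldots,e_\ell$ be the steps of a long red path in $Y$. By~\eqref{eq:increase},
$$i\le r(e_i)\le R-(\ell-i)\le i+s\;.$$
Together with Observation~\ref{obs:glue}, this gives three rules for attaching further steps inside $Y$ while keeping the path red.
\begin{enumerate}
\item[(a)] Let $x\le R$ and $0\le i\le(x-2s)^+$. The initial segment of length $i$ can be followed by any step $e$ that starts at its last vertex and has $r(e)\ge x$.
\item[(b)] Let $x\ge0$ and $0\le i\le(R-x-2s)^+$. The final segment of length $i$ can be preceded by any step $e$ that ends at its first vertex and has $r(e)\le x$.
\item[(c)] Let $x'\ge0$, $x\le R$ and $1\le i\le x-x'-3s$. The segment $e_{x'+s+1},\ldots,e_{x'+s+i}$ can be preceded by any step with $r\le x'$ and followed by any step with $r\ge x$.
\end{enumerate}
Indeed, when $i=0$ there is no triple to check. Otherwise, the last step of the segment in (a) and (c) has $r\le x-s$. The first step in (b) has $r\ge\ell-i+1>x+s$, and the first step in (c) has $r>x'+s$. The same rules hold for blue paths, with $b,B$ in place of $r,R$.

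\paragraph{A popular label.}
Since $R,B\le n-2$, some label $z=(z_1,z_2)$ appears on at least $\binom y2/n^2\ge y^2/(4n^2)$ pairs inside $Y$. For $u\in Y$ put
$$\Gamma(u)=\{w\in Y: w>u,\ C(uw)=z\}\;.$$
Call an ordered pair $(u,v)\in Y^2$, possibly with $u=v$, \emph{bad} if $|\Gamma(u)\cap\Gamma(v)|<4\eta$. Pick $w\in Y$ uniformly at random, let $A=\{u\in Y:w\in\Gamma(u)\}$, and let $\beta$ be the number of bad pairs in $A^2$. Then
$$\E|A|^2\ge(\E|A|)^2\ge \frac{y^2}{16n^4}\qquad\text{and}\qquad \E\beta\le y^2\cdot\frac{4\eta}{y}=\frac{4y^2}{n^7}\;.$$
So for some $w$ we have $|A|^2-n^3\beta/128\ge y^2/(32n^4)$. Fix this $w$ and write $a=|A|$. Then
$$a\ge y/(6n^2)\qquad\text{and}\qquad\beta\le128a^2/n^3\;.$$
In particular $a/(18n^2)\ge4\eta$, as $n$ is large.

Split $A$ into a lower half $A^-$ and an upper half $A^+$, each of size at least $a/3$. At most $O(a/n)\le a/6$ vertices $u\in A$ have more than $a/(18n^2)$ bad partners in $A$. Discard these from $A^-$, and give each remaining $u\in A^-$ a type as follows. If $C(uv)\preceq z$ for at least two thirds of the vertices $v\in A^+$, the type of $u$ is \emph{low}. Otherwise some label $z'\not\preceq z$ satisfies $C(uv)=z'$ for at least $a/(9n^2)$ vertices $v\in A^+$, and we take one such $z'$ as the type of $u$. There are at most $n^2$ types, so there is a set $U$ of at least $a/(6n^2)\ge4\eta$ remaining vertices of the same type. By Claim~\ref{claim:fork}, $U$ contains a left fork.

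\paragraph{Case 1: the type is low.}
Choose nonnegative integers
$$i_1\le(z_1-3s)^+,\quad i_2\le(R-z_1-2s)^+,\quad j_1\le(z_2-3s)^+,\quad j_2\le(B-z_2-2s)^+$$
with sum $n-2$. This is possible because the four upper bounds add up to at least $R+B-10s\ge n$. Follow the red path of the left fork for $i_1$ steps to a vertex $p$, and its blue path for $j_1$ steps to a vertex $p'$. The set
$$T=\{v\in A^+:C(pv)\preceq z\text{ and }C(p'v)\preceq z\}$$
has size at least $|A^+|/3\ge4\eta$, so it contains a right fork. Keep the last $i_2$ red steps of this fork, starting at a vertex $q$, and its last $j_2$ blue steps, starting at a vertex $q'$.

Since $Y$ is $s$-thin and $z$ is the label of a pair inside $Y$, we have $z_1-s<r(pq)\le z_1$ and $z_2-s<b(p'q')\le z_2$. By (a) and (b), the step $pq$ joins the two red segments into a red path, and $p'q'$ joins the two blue segments into a blue path. As $U$ and $T$ are disjoint, these paths share only their endpoints. Their total length is $i_1+i_2+j_1+j_2+2=n$, so they form an $n$-gon.

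\paragraph{Case 2: the type is a label $z'\not\preceq z$.}
By the symmetry between the colors we may assume $z'_2>z_2$. Choose nonnegative integers
\begin{gather*}
i_1\le(z'_1-2s)^+,\qquad i_2\le(z_1-z'_1-3s)^+,\qquad i_3\le(R-z_1-2s)^+,\\
j_1\le(z_2-2s)^+,\qquad j_2\le(B-z_2-2s)^+
\end{gather*}
with sum $n-3$. The five upper bounds add up to at least $R+B-11s\ge n$, so this is possible. Define $p$ and $p'$ as before, by following the left fork for $i_1$ red steps and $j_1$ blue steps. The set
$$S=\{v\in A^+:C(pv)=z'\text{ and }(p',v)\text{ is not bad}\}$$
has size at least $a/(9n^2)-a/(18n^2)\ge\eta$. By~\eqref{eq:rich} it contains a long red path. If $i_2\ge1$, let $M$ be the segment of length $i_2$ of this path given by (c) with $x'=z'_1$ and $x=z_1$. If $i_2=0$, let $M$ be any single vertex of $S$. Let $m_0$ and $m_1$ be the first and last vertices of $M$.

The pair $(p',m_1)$ is not bad, so $T=\Gamma(p')\cap\Gamma(m_1)$ contains a right fork. Keep its last $i_3$ red steps, starting at $q$, and its last $j_2$ blue steps, starting at $q'$. We have
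$$C(pm_0)=z'\qquad\text{and}\qquad C(m_1q)=C(p'q')=z\;.$$
Join the three red segments by the steps $pm_0$ and $m_1q$, and the two blue segments by the step $p'q'$. Rules (a), (b) and (c) show that every new triple has the required color, except for the triple $pm_0q$ when $M$ is a single vertex. That triple is red by~\eqref{eq:increase}, since $b(m_0q)=z_2<z'_2=b(pm_0)$.

All of $U$ precedes $M$, and all of $M$ precedes $T$. Hence the two paths share only their endpoints. Their total length is $i_1+i_2+i_3+j_1+j_2+3=n$, so again we have an $n$-gon. This contradiction proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:structure}}

Call $x=R(X)+B(X)-n$ the \emph{excess} of $X$. In a coloring with no $n$-gon it is less than $n$. If $x\ge132$, then $s=\lfloor x/11\rfloor$ satisfies
\begin{equation}\label{eq:s}
11s\le x\le12s\;.
\end{equation}
Applying Lemma~\ref{lemma:closing} to an $s$-thin subset of $X$ therefore gives a set of excess at most $\frac{11}{12}x$. We can then recompute the labels inside this new set and repeat.

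\begin{proof}[Proof of Theorem~\ref{theo:structure}]
By~\eqref{eq:cupcap} we have $N\le4^n$, so a single vertex will do if $n$ is bounded or $t<132$. Otherwise start with $X=[N]$. While the excess $x$ of $X$ is greater than $t$, let $s=\lfloor x/11\rfloor$. Condition (ii) of Observation~\ref{obs:thin} involves at most $2n/s$ functions, each taking at most $n$ values. So $X$ has an $s$-thin subset of size at least $|X|\,n^{-2n/s}$. Apply Lemma~\ref{lemma:closing} to this subset, and replace $X$ by the resulting set.

The excess decreases geometrically. Hence there are $O(\log n)$ rounds, and the values of $n/s$ over all rounds add up to $O(n/t)$. The total loss is a factor $n^{O(n/t+\log n)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:ETV}]
Apply Theorem~\ref{theo:structure} with $t=\sqrt n$, followed by~\eqref{eq:cupcap}. This gives $N\le2^{O(\sqrt n\log n)}\binom{i+j}{i}$ for some nonnegative $i\le a$ and $j\le b$ with $i+j\le n+\sqrt n$. Since $a+b\ge n-2$, we may increase $i$ and $j$ if necessary so that $i+j\ge n-2$. Now decrease them one unit at a time until $i+j=n-2$. There are at most $\sqrt n+2$ such moves, and each divides $\binom{i+j}{i}$ by at most $2n$. The final binomial coefficient is a term of the required sum.
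\end{proof}

\section{The Error Term}\label{sec:error}

In the proof of Theorem~\ref{theo:structure} we lost a factor $n^{2n/s}$ in passing to an $s$-thin set. When $|X|\ge2^n$ we can do better. The partitions of the vertices then make up a sizable part of all partitions in the box, so most of them behave like a random walk, which needs about $s^2$ steps to drift by $s$. We make this precise by a standard chaining argument.

\begin{lemma}\label{lemma:cover}
Let $n$ be sufficiently large, and let $1\le R,B\le n$ and $n^{1/3}\le s\le n$ be integers. Let $\F$ be a family of at least $2^{R+B-12s}$ partitions $B\ge\lambda_1\ge\cdots\ge\lambda_R\ge0$. Then there is a subfamily $\F'$ with
$$|\F'|\ge2^{-O(\sqrt{n/s}+\log n)}\,|\F|$$
in which any two partitions differ by at most $s$ in every coordinate.
\end{lemma}

\begin{proof}
Set $\lambda_0=B$, and for $i\in[R]$ put
$$g_i=\lambda_{i-1}-\lambda_i\;,\qquad S_i=\sum_{j\le i}(g_j-1)=B-\lambda_i-i\;.$$
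Consider the random model in which the $g_i$ are independent, with $\Pr(g_i=k)=2^{-k-1}$ for $k\ge0$. The sequence coming from a given partition has probability $2^{-R-B+\lambda_R}\ge2^{-R-B}$. Hence an event of probability at most $2^{-12s-1}$ holds for at most half the members of $\F$.

Let $m\le2n$ be the smallest power of two with $m\ge R$. By an \emph{interval of scale $L$} we mean the intersection of $[R]$ with a dyadic subinterval of $[m]$ of length $L$. Call an interval $I$ \emph{rough} if $|S_i-S_{\min I}|>s/4$ for some $i\in I$. Intervals with at most one element are not rough. Let $k_L$ be the number of rough intervals of scale $L$.

The variables $g_i-1$ have mean zero, and for $|\theta|\le1/4$ we have
$$\E e^{\theta(g_i-1)}=\frac{e^{-\theta}}{2-e^\theta}\le e^{3\theta^2}\;.$$
Apply Doob's maximal inequality with $\pm\theta$, where $\theta=s/(24\max(L,s))$. It shows that an interval of scale $L$ is rough with probability at most
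$$2e^{3\theta^2L-\theta s/4}\le2e^{-2\mu_L}\;,\qquad\text{where}\quad\mu_L=\frac{s^2}{384\max(L,s)}\;.$$
There are at most $2n/L$ intervals of scale $L$, and they are rough independently of each other. So $\E e^{\mu_Lk_L}\le\exp(4ne^{-\mu_L}/L)$. By Markov's inequality, with probability at least $1-e^{-13s}$,
\begin{equation}\label{eq:rough}
k_L\le\frac{13s}{\mu_L}+\frac{4ne^{-\mu_L}}{L\mu_L}\;.
\end{equation}
Call a sequence \emph{typical} if~\eqref{eq:rough} holds at every scale and at most $13$ of the $g_i$ exceed $s$. The probability of not being typical is at most
$$(\log n+2)e^{-13s}+n^{14}2^{-14s}\le2^{-12s-1}\;,$$
since $s\ge n^{1/3}$ and $n$ is large. Thus at least half the members of $\F$ are typical.

We claim that a typical partition has at most $k=O(\sqrt{n/s}+\log n)$ rough intervals. The scales $L>\sqrt{ns}$ have only $O(\sqrt{n/s})$ intervals altogether. For $L\le\sqrt{ns}$ we use~\eqref{eq:rough}. Its first term is $O(L/s+1)$, and these add up to $O(\sqrt{n/s}+\log n)$. Its second term is less than $1$ when $L<s$. When $L\ge s$ it is at most $4n/(L\mu_L^2)=O(nL/s^4)=O(L/s)$, because $s^3\ge n$. This proves the claim.

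We now assign a code to each typical partition. Starting with the interval of scale $m$, repeatedly split rough intervals into their two dyadic halves. This divides $[R]$ into at most $k+1$ nonempty intervals that are not rough. The code consists of the splitting tree, together with the integer $\lfloor2S_{\min I}/s\rfloor$ for each of these final intervals $I$.

There are $2^{O(k)}$ possible trees. If $I,I'$ are consecutive final intervals, then $|S_{\min I'}-S_{\min I}|\le s/4+s$ unless $g_{\min I'}>s$. So, apart from the first recorded integer and at most $13$ others, each differs from the previous one by at most $3$. Since $|S_i|\le n$, the positions and values of the exceptions can be chosen in $n^{O(1)}$ ways. Hence there are $2^{O(k)}n^{O(1)}$ codes.

Let $\F'$ be a largest set of typical members of $\F$ with the same code. For any two of them, the values of $S_i$, and therefore those of $\lambda_i$, differ by at most $s/4+s/2+s/4=s$.
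\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Only the upper bound needs proof, and we may assume that $n$ is large. Fix a coloring of $K^3_N$ with no $n$-gon. Start with $X=[N]$, and repeat the following round as long as the excess $x$ of $X$ is at least $12n^{1/3}$.

Compute the labels in $X$, and let $s=\lfloor x/11\rfloor$. By~\eqref{eq:s}, we have $n^{1/3}\le s\le n$ and $2^n\ge2^{R(X)+B(X)-12s}$. Distinct vertices have distinct partitions, so Lemma~\ref{lemma:cover} applies to any set of at least $2^n$ vertices of $X$. Apply it first to the partitions $\lambda(v)$, and then to the conjugates $\lambda'(v)$ of the surviving vertices. By Observation~\ref{obs:thin}(i), the resulting set is $s$-thin. Apply Lemma~\ref{lemma:closing} to it, and replace $X$ by the set obtained. This round loses a factor $2^{O(\sqrt{n/s}+\log n)}$ and reduces the excess to at most $\frac{11}{12}x$. It is valid provided the sets to which Lemma~\ref{lemma:cover} is applied have at least $2^n$ elements.

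There are $O(\log n)$ rounds. The excesses at the start of the rounds decrease geometrically and are all at least $12n^{1/3}$, so $\sum\sqrt{n/s}=O(n^{1/3})$. Hence there is an absolute constant $c$ such that the loss accumulated at any point of the process is at most $2^{cn^{1/3}}$.

Suppose that $N\ge2^{n+(c+12)n^{1/3}}$. Then every set in the process has at least $2^{n+12n^{1/3}}$ elements, so all rounds are valid. The final set has excess less than $12n^{1/3}$, so by~\eqref{eq:cupcap} it has fewer than $2^{n+12n^{1/3}}$ elements. This is a contradiction.
\end{proof}

\section{Concluding Remarks and Open Problems}\label{sec:conclude}

\paragraph{The second-order term:}
Theorem~\ref{theo:main} does not settle the conjecture $\ES(n)=2^{n-2}+1$, and by~\cite{BV} no argument valid for all colorings can. It would be interesting to know how much geometry really contributes. Is $H(n)/2^n$ unbounded? Is it bounded by a polynomial in $n$? Lemma~\ref{lemma:closing} accounts for only $O(\log^2n)$ of our error term. The rest comes from passing to a thin set, at a cost of about $n/s^2$ in the exponent in the last round, and from the final excess of order $s$. These balance at $s=n^{1/3}$, so a better bound seems to require closing a polygon without making the whole set thin.

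\paragraph{Weighted tournaments:}
In the setting of Chv\'atal and Koml\'os~\cite{CK}, the pairs of $[N]$ carry distinct real weights. Color $u<v<w$ red if $vw$ is heavier than $uv$, and blue otherwise. Theorem~\ref{theo:main} then shows that $2^{n+O(n^{1/3})}$ vertices force two internally disjoint monotone paths with common endpoints and total length $n$, one with increasing weights and one with decreasing weights. Taking the slopes of a point set as weights shows that the base $2$ is optimal here too.

\paragraph{More colors:}
With $q$ colors one can ask for $q$ monochromatic paths, one in each color, with common endpoints and total length $n$. The vertices then correspond to $(q-1)$-dimensional partitions~\cite{MS}. Is the logarithm of this Ramsey number asymptotic to the logarithm of the largest number of such partitions in a box whose sides add up to $n$? Theorem~\ref{theo:main} is the case $q=2$. For $q\ge3$ Observation~\ref{obs:glue} has no direct analogue, since a large increase in one coordinate of the label no longer rules out all the other colors.

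\end{document}
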